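\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathabx,enumitem,epigraph,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}[thmintro]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\newtheorem{questintro}[thmintro]{Question}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\HH}{\mathcal H}
\newcommand{\frakS}{\mathfrak S}
\newcommand{\frakK}{\mathfrak K}
\newcommand{\frakT}{\mathfrak T}
\newcommand{\nest}{\sqsubseteq}
\newcommand{\propnest}{\sqsubsetneq}
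\newcommand{\orth}{\bot}
\newcommand{\trans}{\pitchfork}
\newcommand{\gate}{\mathfrak g}
\newcommand{\dist}{\mathrm d}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\Bg}{\operatorname{Big}}

\title[Quasi-isometry invariance in rank two]{Hierarchically hyperbolic groups of rank two:\\ invariance under quasi-isometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a finitely generated group which is quasi-isometric to a hierarchically hyperbolic group (HHG) of rank at most two is itself a HHG if and only if none of its elements acts on a $\Z^2$ subgroup with order three. In particular, being a HHG of rank at most two is a quasi-isometry invariant of torsion-free groups. The analogous statement is false in rank three.

As applications, every group quasi-isometric to a one-ended, non-abelian, two-dimensional right-angled Artin group is a HHG, and the class of short HHG is closed under quasi-isometries, up to the same order three obstruction. The proof shows that quasi-isometries preserve a reduced hierarchical structure, except for its quasilines, and then rebuilds the quasilines from quasimorphisms.
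\end{abstract}

\maketitle

\epigraph{That which we call a rose\\ By any other name would smell as sweet.}{William Shakespeare, \textit{Juliet}}

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

A hierarchically hyperbolic structure, in the sense of Behrstock, Hagen, and Sisto \cite{HHSI,HHSII}, describes a metric space through a family of projections to hyperbolic spaces. For a finitely generated group this can mean two things. The Cayley graph may be a hierarchically hyperbolic \emph{space} (HHS), a property which passes through quasi-isometries by definition. Or it may carry such a structure which is invariant under left multiplication, in which case one speaks of a hierarchically hyperbolic \emph{group} (HHG). Most algebraic consequences of the theory need the second property, so one would like to know whether it, too, can be read off the geometry.

In general it cannot. Petyt and Spriano showed that the $(3,3,3)$ triangle group is not a HHG, although it is virtually $\Z^2$ \cite{PS}: a rotation of order three preserves no pair of coordinate axes.

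\subsection*{The only obstruction in rank two}
The \emph{rank} of a HHG is the largest number of pairwise orthogonal unbounded domains. The HHG of rank at most one are the hyperbolic groups. Those of rank at most two include right-angled Artin and Coxeter groups on triangle-free graphs, fundamental groups of compact special square complexes, and cocompact lattices in products of two trees. They also include Mangioni's \emph{short} HHG \cite{Man1}, such as Artin groups of large and hyperbolic type, graph manifold groups, and extensions of Veech groups. We show that, throughout this class, the example of Petyt and Spriano accounts for everything that can go wrong.

\begin{thmintro}[see Theorem~\ref{thm:main}]\label{intro:main}
Let $\Gamma$ be a finitely generated group which is quasi-isometric to a HHG of rank at most two. The following are equivalent:
\begin{enumerate}
\item $\Gamma$ is a HHG;
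\item no element of $\Gamma$ normalises a subgroup isomorphic to $\Z^2$ and acts on it with order three;
\item no finite order element of $\Gamma$ does so.
\end{enumerate}
\end{thmintro}

\begin{corintro}\label{intro:torsionfree}
Among finitely generated groups without elements of order three, being a HHG of rank at most two is a quasi-isometry invariant.
\end{corintro}

The bound on the rank is sharp: a Leary--Minasyan group \cite{LM} is torsion-free and quasi-isometric to $\Z^2\times F_2$, yet it is not even virtually a HHG (see \cite{Button} and Remark~\ref{rem:LM}).

A group satisfying the conditions of Theorem~\ref{intro:main} inherits properties which are not visibly geometric. For instance, it has a coarsely equivariant coarse median \cite{HHSII}. It also acts properly and coboundedly on an injective metric space, is semihyperbolic, and has solvable conjugacy problem \cite{HHP}.

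\subsection*{Applications}
The obstruction only lives on isolated flats. When there are none, no assumption on $\Gamma$ is needed.

\begin{corintro}[see Corollary~\ref{cor:raag}]\label{intro:raag}
Let $G$ be a right-angled Artin group on a connected triangle-free graph with at least three vertices. Every finitely generated group quasi-isometric to $G$ is a HHG.
\end{corintro}

Short HHG are defined by algebraic data, namely an action on a graph with cyclic-by-hyperbolic vertex stabilisers. It turns out that the geometry determines such data.

\begin{thmintro}[see Theorem~\ref{thm:short}]\label{intro:short}
Let $G$ be a short HHG, or any HHG of rank at most two in which $F_2\times F_2$ does not quasi-isometrically embed. Every finitely generated group which is quasi-isometric to $G$, and satisfies the conditions of Theorem~\ref{intro:main}, is a short HHG.
\end{thmintro}

\subsection*{Earlier work}
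Conclusions like that of Theorem~\ref{intro:main} were available for particular families, where they follow from an explicit description of the quasi-isometry class. This is the case for graph manifolds \cite{KL}, $\Z$-by-hyperbolic groups \cite{Margolis}, admissible graphs of groups \cite{MN}, and extensions of lattice Veech groups \cite{DDLS}. Huang and Kleiner cubulated the groups quasi-isometric to a right-angled Artin group with finite outer automorphism group, in all dimensions \cite{HK}; Corollary~\ref{intro:raag} has no such finiteness assumption. Crystallographic obstructions to being a HHG are studied further in \cite{AH,CCT}. Among the rigidity results just listed, only that of Margolis \cite{Margolis} enters our proof.

\subsection*{Straightening the quasilines}
A given structure is usually not preserved by quasi-isometries. Indeed, Mangioni produced a continuum of coarse median structures on many HHG, by using quasimorphisms to tilt the quasilines at the bottom of the hierarchy \cite{Man1,Man2}. We use this flexibility in the opposite direction, and look for a tilt which the unknown group $\Gamma$ preserves. There are three steps.
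\begin{enumerate}
\item We merge all domains with the same orthogonal complement. This is an analogue, at every level of the hierarchy, of a construction of Abbott, Behrstock, and Durham \cite{ABD}.
\item We show that quasi-isometries respect all the resulting coordinates, apart from those valued in quasilines. Here we follow the strategy of hinges from \cite{quasiflats}, which must be adapted because some hinges are not intersections of flats.
\item We replace each quasiline by one which $\Gamma$ preserves. The idea of building coordinate spaces from quasimorphisms comes from \cite{HMS,HRSS,Man1}. We obtain our quasimorphisms by running the maximising lift argument of Neumann and Reeves \cite{NR} in a locally infinite Cayley graph.
\end{enumerate}

\subsection*{Future directions}
We do not settle the problem in higher rank.
\begin{questintro}
Let $\Gamma$ be quasi-isometric to a HHG of any rank. Can one decide whether $\Gamma$ is a HHG from the way it commensurates its abelian subgroups?
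\end{questintro}
The third step above would have to change, as it uses that the complement of a quasiline is hyperbolic. Over a general base, a central extension can be quasi-isometrically trivial without being bounded \cite{FS,AM}.

\subsection*{Overview of the paper}
Section~\ref{sec:background} collects the results we quote. The three steps occupy Sections~\ref{sec:reduced}, \ref{sec:qi}, and~\ref{sec:lines}. Theorem~\ref{intro:main} and its corollaries are proved in Section~\ref{sec:main}, and Theorem~\ref{intro:short} in Section~\ref{sec:short}.

\section{Background}\label{sec:background}

\begin{notation}
A constant is \emph{uniform} if it depends only on the groups, structures, and quasi-isometry constants at hand, and not on points or domains. We write $A\lesssim B$ if $A\le CB+C$ for a uniform $C$, and $A\asymp B$ if also $B\lesssim A$. The words \emph{close} and \emph{near} refer to uniform bounds, while \emph{large} and \emph{far} mean exceeding a suitably chosen uniform constant. When we speak of geodesics in a quasigeodesic hyperbolic space, we mean geodesics in a fixed quasi-isometric graph.
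\end{notation}

\subsection{The axioms}
We use the following version of the definition, which is equivalent to the original one by \cite[Remark 1.3 and Proposition 1.11]{HHSII}.

\begin{defn}\label{defn:HHS}
A \emph{HHS structure} on a quasigeodesic space $X$ consists of a set $\frakS$ of \emph{domains}, uniformly hyperbolic spaces $\C U$, and uniformly coarsely Lipschitz, coarsely surjective maps $\pi_U\colon X\to\C U$. Writing $\dist_U$ for distances between projections, one requires the following.
\begin{enumerate}
\item \textbf{(Relations.)} $\frakS$ has a partial order $\nest$, with a maximum $S$ and chains of bounded length. It also has a symmetric relation $\orth$, which passes to nested domains and never relates comparable ones. For $U\nest T$, the domains nested in $T$ and orthogonal to $U$, if any, are all nested in a single $T'\propnest T$, called a container. Domains which are neither comparable nor orthogonal are \emph{transverse}, written $U\trans V$.
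\item \textbf{(Relative projections.)} If $V\propnest W$ or $V\trans W$, there is a uniformly bounded set $\rho^V_W\subseteq \C W$. If $U\nest V$, then $\rho^U_W$ and $\rho^V_W$ are close whenever both are defined.
\item \textbf{(Consistency.)} If $V\trans W$, then $\dist_V(x,\rho^W_V)$ and $\dist_W(x,\rho^V_W)$ are never both large.
\item \textbf{(Bounded geodesic image.)} If $V\propnest W$ and $\dist_V(x,y)$ is large, then every geodesic from $\pi_W(x)$ to $\pi_W(y)$ passes near $\rho^V_W$.
\item \textbf{(Large links.)} Given $W,x,y$, there are $T_1,\dots,T_m\propnest W$, with $m\lesssim\dist_W(x,y)$, such that every $V\propnest W$ with $\dist_V(x,y)$ large is nested in some $T_i$.
\item \textbf{(Partial realisation.)} Given pairwise orthogonal $V_j$ and points $c_j\in\C V_j$, some $x\in X$ projects near every $c_j$ and near every $\rho^{V_j}_W$.
\item \textbf{(Uniqueness.)} A bound on all the $\dist_U(x,y)$ gives a bound on $\dist_X(x,y)$.
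\end{enumerate}
A finitely generated group $G$ is a \emph{HHG} if its word metric has a HHS structure on which $G$ acts, with finitely many orbits of domains. This means that $G$ preserves the relations, and acts by isometries $\C U\to\C(gU)$ which commute with the projections and the relative projections.
\end{defn}

\subsection{Standard tools}
The following facts are in \cite[Sections 4, 5, and 7]{HHSII}. The \emph{distance formula} says that $\dist_X(x,y)$ is comparable to the sum of those $\dist_U(x,y)$ which exceed any fixed large threshold. There is a \emph{coarse median} $\mu$, which projects to the centre of a triangle in each $\C U$. If $X$ is hyperbolic, then $\mu$ is also the centre in $X$ \cite[Theorem 4.2]{NWZ}.

The \emph{product region} $P_U$ consists of the points which project within a fixed large distance of every $\rho^U_V$. A point lies near $P_U$ exactly when it projects near every $\rho^U_V$. Given $x,y\in X$, there is a point $[x,y]_U\in P_U$ which has, coarsely, the coordinates of $x$ on domains nested in $U$, and those of $y$ on domains orthogonal to $U$. The \emph{gate} $\gate_U(x)=[x,x]_U$ is a coarsely Lipschitz coarse retraction onto $P_U$. By looking at coordinates, one sees that
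\begin{equation}\label{eq:gate}
\text{if $P_U$ and $P_V$ come close, then $\gate_U(P_V)$ lies near $P_V$.}
\end{equation}
For fixed $y$, we call $\{[x,y]_U\mid x\in X\}$ a \emph{$U$-slice}. It is a HHS whose domains are those nested in $U$. All $U$-slices are canonically quasi-isometric, and we identify them with a single space $F_U$. In this way every $x\in X$ has an \emph{$F_U$-coordinate}.

A \emph{standard orthant} is a product of hierarchy rays $r_i\subseteq F_{U_i}$, where the $U_i$ are pairwise orthogonal and each $\pi_{U_i}(r_i)$ is unbounded.

\begin{thm}[{\cite[Theorem 1.15, Corollary 2.16, Theorem A]{quasiflats}}]\label{thm:BHS}
Consider HHS whose bounded coordinate spaces are uniformly bounded. Among these the rank $\nu$ is a quasi-isometry invariant, and those with $\nu\le1$ are hyperbolic. Moreover, the image of any quasi-isometric embedding of $\R^\nu$ is at finite Hausdorff distance from a finite union of standard $\nu$-dimensional orthants.
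\end{thm}

\begin{thm}[{\cite[Proposition 2.4]{asdim}}]\label{thm:factored}
Let $\mathfrak U\subseteq\frakS$ be closed under passing to nested domains. Coning off all $U$-slices, for $U\in\mathfrak U$, yields a HHS with domains $\frakS-\mathfrak U$ and the same projections.
\end{thm}

\begin{thm}[{\cite[Theorem 5.1]{PS}}]\label{thm:eyries}
Let $H$ be a subgroup of a HHG. There are pairwise orthogonal domains $W_j$, with each $\pi_{W_j}(H)$ unbounded, such that every $V$ with $\pi_V(H)$ unbounded is nested in some $W_j$.
\end{thm}

Call a group \emph{$\Z$-by-hyperbolic} if it has an infinite cyclic normal subgroup with non-elementary hyperbolic quotient.

\begin{thm}[\cite{Margolis}]\label{thm:margolis}
A finitely generated group quasi-isometric to a $\Z$-by-hyperbolic group is $\Z$-by-hyperbolic.
\end{thm}

Finally, suppose that a HHS has no three pairwise orthogonal domains. Then it is coarse median of rank at most two \cite[Theorem 7.3]{HHSII}. Hence its asymptotic cones are bi-Lipschitz to CAT(0) spaces \cite{Bow16,Bow18}, and their locally compact subsets have dimension at most two \cite{Bow13}.

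\section{The reduced structure}\label{sec:reduced}

From now on $(G,\frakS)$ is a HHG of rank at most two. Let $\frakS^\infty$ be the set of domains with unbounded coordinate space. Since there are finitely many orbits, the other coordinate spaces are uniformly bounded, and we ignore them in all estimates.

\subsection{Closed domains}

\begin{lemma}\label{lem:perp}
Let $U_1,\dots,U_k\in\frakS^\infty$, with $k\ge1$, and let $\mathcal A$ be the set of unbounded domains orthogonal to all of them. If $\mathcal A$ is non-empty, then it has a $\nest$-maximum. Moreover, for $k=1$, the set $\{[1,y]_{U_1}\mid y\in G\}$ lies in a finite neighbourhood of $\Stab_G(U_1)$.
\end{lemma}

\begin{proof}
Let $Y$ be the image of the composition of the $k$ maps $y\mapsto[1,y]_{U_i}$. Then $\pi_V(Y)$ is coarsely dense for $V\in\mathcal A$, and uniformly bounded for all other $V$. Choose $x_i$ with $\dist_{U_i}(1,x_i)$ large. By the distance formula, the points $[1,y]_{U_i}$ and $[x_i,y]_{U_i}$ stay within some distance $D$ of $y$, as $y$ varies in $Y$. So $y^{-1}U_i$ is one of the finitely many domains on which the ball $B(1,D)$ has large projection. Thus $Y$ lies in finitely many right cosets of $H=\bigcap_i\Stab_G(U_i)$, which gives the last assertion.

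In particular $\pi_V(H)$ is unbounded for every $V\in\mathcal A$, so $V$ is nested in one of the domains $W_j$ from Theorem~\ref{thm:eyries}. As $H$ preserves $P_{U_i}$, this $W_j$ is nested in or orthogonal to $U_i$. The first option is excluded by $V\orth U_i$, so $W_j\in\mathcal A$. Two orthogonal elements of $\mathcal A$, together with $U_1$, would violate the bound on the rank. Hence $W_j$ does not depend on $V$.
\end{proof}

\begin{defn}
If $U\in\frakS^\infty$ is orthogonal to some unbounded domain, let $U^\orth$ be the largest such domain, and set $\cl(U)=U^{\orth\orth}$. For all other $U\in\frakS^\infty$ set $\cl(U)=S$. Domains of the form $U^\orth$ are called \emph{closed}. Let $\frakK$ be the set of closed domains, and let $\frakT=\frakK\sqcup\{S\}$.
\end{defn}

It follows formally that $W\mapsto W^\orth$ is an order-reversing involution of $\frakK$. It also follows that $\cl$ fixes $\frakK$, preserves $\nest$ and $\orth$, and satisfies $U\nest\cl(U)$.

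\begin{lemma}\label{lem:regions}
Let $W\in\frakK$.
\begin{enumerate}
\item\label{it:close} $P_W$ is quasi-isometric to $F_W\times F_{W^\orth}$, and is Hausdorff-close to $P_{W^\orth}$. If $V\in\frakK$ is not transverse to $W$, then $P_V$ and $P_W$ come close. If $\cl(U)=W$, then $P_U$ lies near $P_W$.
\item\label{it:cobounded} $\Stab_G(W)$ acts coboundedly on $P_W$. Each ball meets $P_V$ for only finitely many $V\in\frakK$.
\item\label{it:types} $F_W$ is hyperbolic, and each of its points is near a bi-infinite geodesic. Either every point of $F_W$ is near the centre of an ideal triangle, or $F_W$ is a quasiline. In the second case $\pi_W\colon F_W\to\C W$ is a quasi-isometry, and no unbounded domain is properly nested in $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
\eqref{it:close} The product decomposition follows from the distance formula. Product regions of orthogonal domains come close, by partial realisation. Since $P_W$ and $P_{W^\orth}$ constrain the same unbounded coordinates, they are Hausdorff-close. If $V\nest W$ then $V\orth W^\orth$, so the second assertion follows. Finally, let $\cl(U)=W$, and let $Z$ be an unbounded domain for which $\rho^W_Z$ is defined. Then $Z$ is not orthogonal to $U$, because $U^\orth=W^\orth$. So $\rho^U_Z$ is defined, and is close to $\rho^W_Z$.

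\eqref{it:cobounded} The group $H=\Stab_G(W)=\Stab_G(W^\orth)$ coarsely preserves the product decomposition. By Lemma~\ref{lem:perp}, a neighbourhood of $H$ contains a slice in each of the two directions. Given a point of $P_W$, one element of $H$ therefore brings its second coordinate into a fixed bounded set, and another brings the resulting point into a fixed ball. Local finiteness follows, as there are finitely many orbits of domains.

\eqref{it:types} $F_W$ has rank one, so it is hyperbolic. The action of $H$ on the unbounded hyperbolic space $\C W$ is cobounded, hence has a loxodromic element. Its orbit gives a bi-infinite quasigeodesic in $F_W$, which $\pi_W$ embeds quasi-isometrically. Everything now follows from the cobounded quasi-action of $H$ on $F_W$, according to whether $\partial F_W$ has more than two points or not.
\end{proof}

We call $W\in\frakK$ \emph{linear} if $F_W$ is a quasiline, and denote linear domains by $\ell$. All other elements of $\frakT$ are \emph{non-linear}. If $\ell$ and $\ell^\orth$ are both linear, they form an \emph{isolated pair}, and are transverse to all other closed domains. Let $\frakK_0\subseteq\frakK$ be the complement of the isolated pairs.

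If $V\nest W$ are closed, we view $F_V$ as a quasiconvex subset of $F_W$, namely the set of $F_W$-coordinates of points of $P_V$. The $F_V$-coordinate of a point is then the closest point projection of its $F_W$-coordinate.

\subsection{Merging domains}
For $W\in\frakT$, apply Theorem~\ref{thm:factored} to $F_W$ (where $F_S=G$), coning off the domains which are nested in some closed $T\propnest W$. Call the result $\D W$. Let $p_W\colon G\to\D W$ be induced by the $F_W$-coordinate, and let $\delta_W$ denote distances between $p_W$-images. For $T\in\frakK$, a \emph{$T$-step} is a pair of points near a common $T$-slice. Equivalently, it is a pair of points near $P_T$ with close $F_{T^\orth}$-coordinates.

\begin{lemma}\label{lem:DW}
Let $W\in\frakT$.
\begin{enumerate}
\item\label{it:DF} $\delta_W(x,y)$ is comparable to the sum of the large $\dist_U(x,y)$ with $\cl(U)=W$.
\item $\D W$ is hyperbolic, and $p_W$ sends $\mu$ to the centre of a triangle.
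\item\label{it:chain} Any two points of a $W$-slice are joined by a \emph{chain}: a sequence in the slice, projecting to a uniform quasigeodesic of $\D W$, whose consecutive terms are either close or form a $T$-step for some closed $T\propnest W$.
\item\label{it:twopoints} If $W\in\frakK$, then $\partial\D W$ has at least two points. If $W$ is linear, then $F_W\to\D W$ is a quasi-isometry.
\end{enumerate}
\end{lemma}

\begin{proof}
The unbounded domains of the HHS $\D W$ are those with closure $W$, and no two of them are orthogonal. This gives the first two items. For the third, take a geodesic in the coned-off space; its cone edges cross slices of various domains $U$. If $\C U$ is bounded, then Theorem~\ref{thm:factored}, applied to $F_U$, shows that a $U$-slice can be crossed using boundedly many edges and slices of domains properly nested in $U$. By induction we may thus assume that only unbounded $U$ occur. Two points of such a $U$-slice form a $\cl(U)$-step, by Lemma~\ref{lem:regions}.\eqref{it:close}. For the last item, note that $\pi_W$ factors through $\D W$, and use the loxodromic element from the proof of Lemma~\ref{lem:regions}.
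\end{proof}

\begin{prop}\label{prop:reduced}
The maps $p_W\colon G\to\D W$, for $W\in\frakT$, form a HHS structure, with the relations induced from $\frakS$ and with relative projections $p_W(P_V)$.
\end{prop}

\begin{proof}
We go through Definition~\ref{defn:HHS}. Orthogonal pairs are only nested in $S$, and $V^\orth$ is a container for $V$. If $V\propnest W$ or $V\trans W$, then no domain with closure $W$ is nested in $V$ or in $V^\orth$. So $p_W(P_V)$ is uniformly bounded, by Lemma~\ref{lem:DW}.\eqref{it:DF}. The compatibility of relative projections follows from Lemma~\ref{lem:regions}.\eqref{it:close}, and uniqueness follows from Lemma~\ref{lem:DW}.\eqref{it:DF}.

\medskip
\textbf{Consistency.} Suppose that $V\trans W$, and that $\delta_V(x,P_W)$ and $\delta_W(x,P_V)$ are large. Then $\dist_U(x,P_W)$ and $\dist_{U'}(x,P_V)$ are large, for some $U,U'$ with closures $V,W$. These domains are transverse, as their closures are. Since $P_{U'}$ lies near $P_W$ and $P_U$ near $P_V$, this contradicts consistency in $\frakS$.

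\medskip
\textbf{Bounded geodesic image.} If $V\propnest W$ and $\delta_V(x,y)$ is large, then so is $\dist_U(x,y)$ for some $U$ with closure $V$. By consistency and bounded geodesic image in $\frakS$, the point $\mu(x,y,\gate_U(x))$ lies near $P_U$, hence near $P_V$. Its image in $\D W$ lies near any geodesic from $p_W(x)$ to $p_W(y)$.

\medskip
\textbf{Large links.} We may move $x$ and $y$ to a common $W$-slice. Join them by a chain, and let the $T_i$ be the domains of its steps. Suppose that $V\propnest W$ and $\delta_V(x,y)$ is large. The chain splits into an initial and a final part which stay far from $p_W(P_V)$, and a middle part of bounded length. By bounded geodesic image, two consecutive terms of the middle part have large $\delta_V$-distance. They form a $T_i$-step, and so $V\nest T_i$.

\medskip
\textbf{Partial realisation.} For one domain, use a gate. For $V\orth V'$, the point $[x,\gate_{V'}(x')]_V$ lies near both $P_V$ and $P_{V'}$, and realises $p_V(x)$ and $p_{V'}(x')$.
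\end{proof}

We call this the \emph{reduced structure}. By Lemma~\ref{lem:DW}.\eqref{it:DF}, a closed domain has coarsely the same product region and slices in $\frakT$ as in $\frakS$.

\begin{notation}\label{not:block}
The \emph{block} of a linear domain $\ell$ is $\{\ell,\ell^\orth\}$, and we set $\Delta_\ell=\delta_\ell+\delta_{\ell^\orth}$. The block of a non-linear domain $W$ is $\{W\}$, and we set $\Delta_W=\delta_W$.
\end{notation}

\begin{lemma}\label{lem:blocks}
If $\ell$ is linear, then every closed $V\ne\ell$ which is not nested in $\ell^\orth$ is transverse to $\ell^\orth$. Consequently, if $V\trans W$, then every member of the block of $V$ is transverse to every member of the block of $W$, and $P_V$ has uniformly bounded $\Delta_W$-diameter.
\end{lemma}

\begin{proof}
As $\ell$ is minimal in $\frakK$, the domain $\ell^\orth$ is maximal in $\frakK$ and is orthogonal only to $\ell$. This is the first assertion. The second follows by applying it at most twice.
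\end{proof}

\section{What quasi-isometries preserve}\label{sec:qi}

In this Section $f\colon G\to G$ is a quasi-isometry, and uniform constants may depend on its quality. We assume that $\frakK\neq\emptyset$, as otherwise $G$ is hyperbolic.

\subsection{The graph of hinges}
A \emph{hinge} is a point $\xi\in\partial\D V$, for some $V\in\frakK$ which we denote by $\dom\xi$. For $W\in\frakK$, the Gromov boundary $\partial F_W$ is identified with the set of hinges whose domain is nested in $W$ \cite[Theorem 4.3]{DHS}. If a sequence in $F_W$ converges to $\xi$, then so does its image in $\D(\dom\xi)$.

Let $\HH$ be the graph whose vertices are the hinges, where two hinges are adjacent if their domains are orthogonal. The link of $\xi$ is $\partial F_{(\dom\xi)^\orth}$. An edge $\{\xi,\eta\}$ determines a standard orthant $O(\xi,\eta)$, up to finite Hausdorff distance, namely a product of geodesic rays towards $\xi$ and $\eta$. All two-dimensional standard orthants of the reduced structure arise in this way. A \emph{standard flat} is a product of bi-infinite geodesics in some $F_W\times F_{W^\orth}$. Its four orthants form a $4$-cycle in $\HH$.

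Call a hinge \emph{thin} if its valence is two, and \emph{thick} otherwise. A hinge $\eta$ is thin exactly when $\dom\eta=\ell^\orth$ for a linear $\ell$, and then its neighbours are the two points of $\partial F_\ell$. So each component of the complement of the thick vertices is one of the following:
\begin{enumerate}[label=(\roman*)]
\item\label{type1} an open edge between thick vertices;
\item\label{type2} the open star of a thin vertex, joining the two thick points of some $\partial F_\ell$;
\item\label{type3} the $4$-cycle of an isolated pair, which is a whole component of $\HH$.
\end{enumerate}
Let $\HH_0$ be obtained from $\HH$ by removing the components of type~\ref{type3}.

\begin{lemma}\label{lem:hinges}
The map $f$ induces an automorphism $f_*$ of $\HH_0$ and a permutation of the isolated pairs. These are compatible with composition, and depend only on $f$ up to bounded distance. If a standard flat $Q$ corresponds to the cycle $c$, then $f(Q)$ is at finite Hausdorff distance from the union of the orthants of the image of $c$.
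\end{lemma}

\begin{proof}
Let $M$ be an asymptotic cone of $G$ with constant basepoint, and let $o\in M$ be the limit of that point. For a finite union of edges $\Sigma\subseteq\HH$, let $|\Sigma|\subseteq M$ be the union of the ultralimits of the corresponding orthants.

\begin{claim}
$|\Sigma|$ is homeomorphic to the infinite cone over $\Sigma$, compatibly with inclusions.
\end{claim}

\begin{proof}[Proof of the Claim]
For a hinge $\xi$ with domain $V$, let $t_\xi(x)$ be the Gromov product of $\xi$ and the $F_V$-coordinate of $x$. This is a coarsely Lipschitz function on $G$. On $O(\xi,\eta)$ it agrees with the first parameter, up to bounded error.

On an orthant $O(\eta,\eta')$ with $\xi\notin\{\eta,\eta'\}$, the function $t_\xi$ is bounded, because the $F_V$-coordinates do not accumulate at $\xi$. Indeed, if $V$ is nested in neither $\dom\eta$ nor $\dom\eta'$, then the orthant has bounded image in $\D V$. If, say, $V\nest\dom\eta$, then these coordinates form the projection to $F_V$ of a ray towards $\eta$, which is bounded or converges to $\eta$.

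The limits of the functions $t_\xi$ therefore identify $|\Sigma|$ with the union of the coordinate quadrants indexed by the edges of $\Sigma$.
\end{proof}

Let $f_\omega$ be the induced homeomorphism of $M$, which fixes $o$. Every orthant lies in a standard flat. So, by Theorem~\ref{thm:BHS}, both $f_\omega$ and its inverse map each $|\Sigma|$ into some $|\Sigma'|$.

Call a point $x\neq o$ of $\bigcup_\Sigma|\Sigma|$ \emph{singular} if, in some $|\Sigma|$ containing it, no neighbourhood of $x$ embeds in the plane. The singular points are those on the rays over thick vertices, and $f_\omega$ preserves them. By considering paths which lie in some $|\Sigma|-\{o\}$, we see that $f_\omega$ permutes these rays. Likewise it permutes the cones over the components \ref{type1}--\ref{type3}, and it preserves incidence.

It also preserves the three types. Type~\ref{type3} is characterised by having no endpoints. A component of type~\ref{type2} shares both endpoints with another component, by Lemma~\ref{lem:DW}.\eqref{it:twopoints}. One of type~\ref{type1} does not, as the two points of $\partial F_\ell$ are never adjacent. This defines $f_*$ and the permutation, in terms of $f_\omega$ alone.

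Finally, the cycle $c$ is a union of thick vertices and whole components, so $f_\omega|c|$ is the cone over the image of $c$. By the Claim, this identifies the orthants which Theorem~\ref{thm:BHS} provides for $f(Q)$.
\end{proof}

The links of the vertices of $\HH_0$ are precisely the sets $\partial F_W$ with $W\in\frakK_0$. Nesting corresponds to inclusion of these sets, and $\partial F_{W^\orth}$ is the set of common neighbours of $\partial F_W$. Thus the formula $f_*(\partial F_W)=\partial F_{fW}$ defines a permutation $W\mapsto fW$ of $\frakK_0$, which preserves nesting, orthogonality, and linearity. We set $fS=S$, and for now we match each isolated pair with its image in an arbitrary way.

\subsection{Uniform control}
To pass from finite to uniform distances we use a standard dimension argument (compare \cite[Section 4]{quasiflats}).

\begin{lemma}\label{lem:uniform}
For every $K$ there is $D$ such that the following holds. Let $P\subseteq G$ be the image of a $K$-coarsely Lipschitz retraction, and let $\varphi\colon\R^2\to G$ be a $K$-quasi-isometric embedding. If the image of $\varphi$ lies in a finite neighbourhood of $P$, then it lies in the $D$-neighbourhood.
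\end{lemma}

\begin{proof}
Otherwise there are $\varphi_n,P_n$ such that $D_n=\sup\dist(\varphi_n(\cdot),P_n)$ is finite and tends to infinity. We may assume that $\dist(\varphi_n(0),P_n)\ge D_n/2$. Rescaling by $D_n$ gives an asymptotic cone $M$, a bi-Lipschitz embedding $\varphi\colon\R^2\to M$, and a Lipschitz retraction $r$ of $M$ onto a closed set $P$. Here $\varphi(0)\notin P$, and $r\varphi$ is at bounded distance from $\varphi$. So CAT(0) geodesics give a proper homotopy from $\varphi$ to $r\varphi$. Its image $N$ is locally compact, hence has dimension at most two.

Let $\Omega=\varphi^{-1}(N-P)$, a non-empty open subset of the plane. We use \v Cech cohomology with compact supports. As $\varphi(\Omega)$ is closed in $N-P$, the dimension bound shows that $H^2_c(N-P)\to H^2_c(\Omega)$ is onto. So is $H^2_c(\Omega)\to H^2_c(\R^2)$. Hence some class $\alpha\in H^2_c(N)$ comes from $N-P$ and satisfies $\varphi^*\alpha\ne0$. But $(r\varphi)^*\alpha=0$, since $r\varphi$ maps into $P$. This contradicts invariance under proper homotopy.
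\end{proof}

\begin{lemma}\label{lem:factors}
For $W\in\frakK$, the set $f(P_W)$ is Hausdorff-close to $P_{fW}$. If $W$ is non-linear, then $f|_{P_W}$ descends to a uniform quasi-isometry $f_W\colon F_W\to F_{fW}$, which sends $F_V$ Hausdorff-close to $F_{fV}$ for every closed $V\nest W$.
\end{lemma}

\begin{proof}
By Lemmas~\ref{lem:hinges} and~\ref{lem:uniform}, $f$ maps each standard flat of $P_W$ near the corresponding standard flat of $P_{fW}$. These flats coarsely cover $P_W$, and the same holds for a quasi-inverse of $f$. This gives the first assertion.

Now let $W$ be non-linear, and let $a\in F_W$ be near the centre of an ideal triangle $\xi_1,\xi_2,\xi_3$. For any $b\in F_{W^\orth}$, the point $(a,b)$ lies near three standard flats whose first factors are the sides of the triangle. Hence
\begin{equation}\label{eq:centre}
\text{the $F_{fW}$-coordinate of $f(a,b)$ is near the centre of $f_*\xi_1,f_*\xi_2,f_*\xi_3$.}
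\end{equation}
This centre does not depend on $b$. So $f_W$ is well defined and coarsely Lipschitz, and by symmetry it is a quasi-isometry. It maps the geodesic between $\xi$ and $\xi'$ near the one between $f_*\xi$ and $f_*\xi'$. Since $F_V$ is coarsely the union of its bi-infinite geodesics, the last assertion follows.
\end{proof}

\begin{prop}\label{prop:coordinates}
For every $W\in\frakT$ and all $x,y\in G$, we have
\[\Delta_{fW}(f(x),f(y))\lesssim\Delta_W(x,y).\]
\end{prop}

\begin{proof}
It is enough to prove that
\begin{equation}\label{eq:goal}
\delta_{fW}(f(x),f(y))\lesssim\Delta_W(x,y).
\end{equation}
For $W=S$, join $x$ to $y$ by a chain. Each $T$-step is mapped near $P_{fT}$, which is bounded in $\D S$. This proves~\eqref{eq:goal}, and shows that $f$ induces a quasi-isometry of $\D S$. Now let $W\in\frakK$.

\medskip
\textbf{Points of $P_W$.} If $W$ is non-linear, the same argument applies to a chain in $F_W$, using $f_W$. If $W=\ell$ is linear, we join $x$ to $y$ by a path of length $\lesssim\delta_\ell(x,y)$ in an $\ell$-slice, followed by a chain in an $\ell^\orth$-slice. A $T$-step of this chain has $T\propnest\ell^\orth$. Then $T^\orth$ properly contains $\ell$, so it is non-linear. By Lemma~\ref{lem:factors} the image of the step is an $fT$-step, and its $\delta_{f\ell}$-length is uniformly bounded. So~\eqref{eq:goal} holds on $P_W$.

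\medskip
\textbf{General points.} Since $\Delta_W(x,\gate_W(x))$ is uniformly bounded, it remains to bound
\[e(x)=\delta_{fW}\big(f(x),f(\gate_W(x))\big).\]
By the previous case, $e(x)-e(x')$ is bounded whenever both $\Delta_W(x,x')$ and $\delta_{fW}(f(x),f(x'))$ are. In particular, $e$ has uniformly bounded oscillation on $P_T$ whenever $T\trans W$, by Lemma~\ref{lem:blocks}.

If instead $T\in\frakK$ is not transverse to $W$, we claim that $e$ is uniformly bounded on $P_T$. Let $x\in P_T$; then $\gate_W(x)$ is near $P_T$, by~\eqref{eq:gate}. Up to replacing $T$ by $T^\orth$, we may assume that $T$ and $W$ are comparable. If $T=W$ there is nothing to prove. If $T\propnest W$, then $f(x)$ and $f(\gate_W(x))$ both lie near $P_{fT}$, which is bounded in $\D(fW)$. If $W\propnest T$, then $T$ is non-linear, and the $F_T$-coordinate of $\gate_W(x)$ is the projection to $F_W$ of that of $x$. The quasi-isometry $f_T$ coarsely intertwines the closest point projections to $F_W$ and $F_{fW}$. So $f(x)$ and $f(\gate_W(x))$ have close $F_{fW}$-coordinates, as claimed.

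Finally, let $x$ be arbitrary, and take a chain $\gate_W(x)=x_0,\dots,x_n=x$ for the domain $S$. In $\D S$, the chain and its image are uniform quasigeodesics, starting near $p_S(P_W)$ and $p_S(P_{fW})$ respectively. By bounded geodesic image, there is a uniformly bounded $m\le n$ such that $\Delta_W(x_m,x)$ and $\delta_{fW}(f(x_m),f(x))$ are uniformly bounded. Now $e(x_0)$ is uniformly bounded, and by the two previous paragraphs $e$ grows by a bounded amount from each $x_i$ to $x_{i+1}$. This bounds $e(x_m)$, and hence $e(x)$.
\end{proof}

\section{Straightening the quasilines}\label{sec:lines}

Let $\Gamma$ be a finitely generated group quasi-isometric to $G$. We transport the reduced structure and the regions $P_W$ to $\Gamma$, keeping the same notation. Section~\ref{sec:qi} then applies to left multiplications, with uniform constants. So $\Gamma$ acts on $\frakK_0$ and on the set of isolated pairs, each $\gamma P_W$ is Hausdorff-close to $P_{\gamma W}$, and
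\begin{equation}\label{eq:invariance}
\Delta_{\gamma W}(\gamma a,\gamma b)\asymp\Delta_W(a,b)\qquad\text{for all }\gamma,a,b\in\Gamma.
\end{equation}
Let $\Gamma_W$ be the stabiliser of $W$ if $W\in\frakK_0$, and the stabiliser of $\{W,W^\orth\}$ if this is an isolated pair. If $a\in P_W$, then $P_{a^{-1}W}$ meets a fixed ball. By local finiteness there are finitely many $\Gamma$-orbits, and $\Gamma_W$ is at finite Hausdorff distance from $P_W$. In particular $\Gamma_W$ is finitely generated and quasi-isometric to $P_W$.

Equation~\eqref{eq:invariance} says that $\Gamma$ preserves the non-linear coordinates. Our goal is to split each $\Delta_\ell$ into two invariant summands.

\subsection{Cyclic directions}

\begin{lemma}\label{lem:cyclic}
Let $\ell\in\frakK_0$ be linear. Then $\Gamma_\ell$ has an infinite cyclic normal subgroup $\langle z\rangle$ with hyperbolic quotient, which acts trivially on $\partial F_{\ell^\orth}$. For $a\in\Gamma_\ell$, the map $m\mapsto z^ma$ is a uniform quasigeodesic, Hausdorff-close to an $\ell$-slice.
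\end{lemma}

\begin{proof}
We first show that $K=\Stab_G(\ell)$ is $\Z$-by-hyperbolic. Let $K^+\le K$ be the subgroup fixing both ends of $\C\ell$, and let $\beta\colon K^+\to\R$ be the Busemann quasimorphism. The group $K$ quasi-acts coboundedly on $F=F_{\ell^\orth}$. For a basepoint $o\in F$, the map $k\mapsto(\beta(k),ko)$ is a quasi-isometry $K^+\to\R\times F$. Let $N$ be the kernel of the action of $K^+$ on $\partial F$. Its elements move all points of $F$ by a uniformly bounded amount, since every point is near the centre of an ideal triangle.

We claim that $N$ is infinite. Infinitely many elements of $K^+$ move $o$ a bounded distance, and balls in $F$ are finite. By the pigeonhole principle, there is $C_0$ such that, for every $R$, infinitely many $k\in K^+$ move each point of $B(o,R)$ by at most $C_0$. Take such a $k$, and let $s$ belong to a fixed finite generating set of $K^+$. Then $|\beta([s,k])|$ is at most the defect of $\beta$. Moreover, $[s,k]$ moves each point of $B(o,R')$ by at most $C_1$, where $C_1$ is independent of $R$ and $R'\to\infty$ with $R$. So $[s,k]$ lies in a finite set which is independent of $R$, and for large $R$ it must lie in $N$. Thus $k$ is central modulo $N$. By coboundedness it has bounded displacement on $F$, so $k\in N$. This proves the claim.

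As $\beta$ is proper on $N$, the group $N$ is virtually infinite cyclic, and it contains an infinite cyclic characteristic subgroup. The quotient of $K$ by that subgroup is quasi-isometric to $F$. So $K$ is $\Z$-by-hyperbolic, and by Theorem~\ref{thm:margolis} so is $\Gamma_\ell$. Let $\langle z\rangle$ be the resulting normal subgroup.

For $a\in\Gamma_\ell$ we have $\dist(a,z^ma)=\dist(1,z^m)$. In particular $z$ has bounded displacement on $P_\ell$, so $z_*$ fixes $\partial F$ pointwise. By~\eqref{eq:centre}, each orbit $\langle z\rangle a$ lies near an $\ell$-slice. Slices have linear growth, so $\dist(1,z^m)/m$ has a positive limit. The orbits are therefore uniform bi-infinite quasigeodesics near quasilines, and they coarsely fill them.
\end{proof}

\subsection{Quasimorphisms from maximising lifts}
The following is a version of the argument of Neumann and Reeves \cite{NR}, which allows infinite generating sets and non-central kernels.

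\begin{lemma}\label{lem:NR}
Let $\langle z\rangle$ be an infinite cyclic normal subgroup of a group $\Lambda$, and let $d$ be the word metric for a possibly infinite generating set. Suppose that $d(1,z^m)\ge|m|/C$ for all $m$, and that the induced Cayley graph of $\Lambda/\langle z\rangle$ is hyperbolic. Then there is a function $\psi\colon\Lambda\times\Lambda\to\R$, Lipschitz in each variable, such that
\[\psi(a,z^mb)=\psi(a,b)+2m,\qquad \psi(\gamma a,\gamma b)=\varepsilon(\gamma)\psi(a,b),\]
where $\gamma z\gamma^{-1}=z^{\varepsilon(\gamma)}$, and such that $\psi(a,b)+\psi(b,c)-\psi(a,c)$ is bounded.
\end{lemma}

\begin{proof}
Set
\[u(a,b)=\max_{m\in\Z}\big(m-2C\,d(z^ma,b)\big),\qquad\psi(a,b)=u(a,b)-u(b,a).\]
The maximum exists because $d(a,z^ma)\ge|m|/C$. The function $u$ is $2C$-Lipschitz in each variable, and satisfies
\[u(z^ja,z^kb)=u(a,b)+k-j,\qquad u(a,b)\ge u(a,c)+u(c,b).\]
Moreover $u(\gamma a,\gamma b)$ equals $u(a,b)$ if $\varepsilon(\gamma)=1$, and $u(b,a)$ otherwise. Only the last assertion remains to be proved.

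Let $m$ realise $u(a,b)$, and let $\sigma$ be a geodesic from $z^ma$ to $b$. Consider a subsegment of $\sigma$ of length $k$, from $c$ to $c'$, and let $\bar k=d(z^jc,c')$ be the distance between its endpoints in the quotient. Then $|j|\le C(k+\bar k)$. Comparing $m$ with $m+j$ gives $j+2C(k-\bar k)\le0$. Hence $k\le3\bar k$, so $\sigma$ projects to a uniform quasigeodesic.

For $c\in\sigma$ we have $u(a,c)+u(c,b)\ge u(a,b)$, and so equality holds. The left-hand side is a Lipschitz function of the image of $c$ in the quotient. Given $a_1,a_2,a_3$, choose $c$ above the centre of the triangle spanned by their images. By the Morse lemma, $u(a_i,a_j)$ and $u(a_i,c)+u(c,a_j)$ differ by a bounded amount for all $i\ne j$. So $\psi(a_i,a_j)$ is within a bounded error of $\psi(c,a_j)-\psi(c,a_i)$, as required.
\end{proof}

\begin{prop}\label{prop:newlines}
Suppose that, for each isolated pair $\{\ell,\ell^\orth\}$, no finite order element of $\Gamma_\ell$ normalises a $\Z^2$ subgroup and acts on it with order three. Then the action of $\Gamma$ on isolated pairs lifts to an action on their members, so that $\Gamma$ acts on $\frakT$. Furthermore, there are maps $p'_W\colon\Gamma\to\D'W$, with associated distances $\delta'_W$, such that:
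\begin{enumerate}[label=(\alph*)]
\item $p'_W=p_W$ if $W$ is non-linear, while $\D'W=\R$ if $W$ is linear;
\item\label{it:split} for every linear $\ell$, the map $(p'_\ell,p'_{\ell^\orth})\colon(\Gamma,\Delta_\ell)\to\D'\ell\times\D'\ell^\orth$ is a uniform quasi-isometry;
\item\label{it:inv} $\delta'_{\gamma W}(\gamma a,\gamma b)\lesssim\delta'_W(a,b)$ for all $W\in\frakT$ and $\gamma,a,b\in\Gamma$.
\end{enumerate}
\end{prop}

\begin{proof}
It suffices to treat one block $\{\ell,\ell^\orth\}$ in each orbit, and to check~\ref{it:inv} for $\gamma\in\Lambda=\Gamma_\ell$. One then translates the new maps by coset representatives, and the constants remain uniform by~\eqref{eq:invariance}. Let $r\colon\Gamma\to\Lambda$ send $a$ to a closest point to $\gate_\ell(a)$. Then $\Delta_\ell(a,r(a))$ is bounded, and by~\eqref{eq:invariance} so is $\Delta_\ell(r(\gamma a),\gamma r(a))$ for $\gamma\in\Lambda$. It is thus enough to define the new maps on $\Lambda$, and to precompose them with $r$.

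\medskip
\textbf{Case 1: $\ell\in\frakK_0$.} The space $(\Lambda,\Delta_\ell)$ is quasi-isometric to $\D\ell\times\D\ell^\orth$. By~\eqref{eq:invariance}, for large $R$ the set $\{t\in\Lambda\mid\Delta_\ell(1,t)\le R\}$ generates $\Lambda$, and its word metric $d$ satisfies $d\asymp\Delta_\ell$. By Lemma~\ref{lem:cyclic}, the orbits of $z$ are quasigeodesics which coarsely coincide with the fibres of the projection to $\D\ell^\orth$. So the quotient Cayley graph is quasi-isometric to the hyperbolic space $\D\ell^\orth$, and Lemma~\ref{lem:NR} applies.

Set $p'_\ell(a)=\psi(1,a)$. Then $\delta'_\ell$ is within bounded error of the $\Lambda$-invariant function $|\psi|$, which gives~\ref{it:inv}. The map $p'_\ell$ is Lipschitz for $d$, and it increases by $2$ under left multiplication by $z$. Given $a,b\in\Lambda$, pick $m$ with $d(z^ma,b)\lesssim\delta_{\ell^\orth}(a,b)$. Then $|m|\lesssim\delta'_\ell(a,b)+\delta_{\ell^\orth}(a,b)$, so the same bound holds for $d(a,b)$. Coarse surjectivity follows by moving along $\langle z\rangle$-orbits. This proves~\ref{it:split}.

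\medskip
\textbf{Case 2: $\{\ell,\ell^\orth\}$ is isolated.} Here $\Lambda$ is quasi-isometric to the plane, so it has a normal subgroup $A\cong\Z^2$ of finite index. It acts properly and cocompactly on $A\otimes\R$ by affine maps, whose linear parts are given by conjugation. An element whose linear part has order three fixes a point, so it has finite order, and is excluded by assumption. A finite subgroup of $\mathrm{GL}_2(\Z)$ without elements of order three is conjugate over $\Q$ to a group of signed permutation matrices. In such a basis, let $p'_\ell$ and $p'_{\ell^\orth}$ be the two coordinates of an orbit map, and let $\Lambda$ permute $\ell$ and $\ell^\orth$ as it permutes the axes. Since $\Delta_\ell$ is comparable to the word metric on $\Lambda$, both properties follow.
\end{proof}

\subsection{Checking the axioms}
A similar replacement of quasilines, in an equivariant setting, is carried out in \cite{Man2}.

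\begin{prop}\label{prop:newHHS}
The maps $p'_W$ form a HHS structure on $\Gamma$, with index set $\frakT$ and relative projections $p'_W(P_V)$.
\end{prop}

\begin{proof}
We have $\delta'_W\lesssim\Delta_W$. Hence, if $\delta'_W(x,y)$ is large, then so is $\delta_{W'}(x,y)$ for some $W'$ in the block of $W$. Recall also that the members of a block have coarsely the same product region. By Lemma~\ref{lem:blocks}, the new relative projections are therefore uniformly bounded, and consistency follows from consistency of the reduced structure. Compatibility of relative projections again follows from Lemma~\ref{lem:regions}.\eqref{it:close}, and uniqueness from Proposition~\ref{prop:newlines}.\ref{it:split}. Linear domains are minimal, so in the next two axioms only the lower domain can have been modified.

\medskip
\textbf{Bounded geodesic image.} Let $\ell\propnest W$, with $\delta'_\ell(x,y)$ large. If $\delta_\ell(x,y)$ is large, or if $W=S$, we use the axiom for the reduced structure. Otherwise $\delta_{\ell^\orth}(x,y)$ is large, and $W\trans\ell^\orth$ by Lemma~\ref{lem:blocks}. By consistency, one of $p_W(x)$ and $p_W(y)$ is already near $p_W(P_\ell)$.

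\medskip
\textbf{Large links.} Let the $T_i$ be given by the reduced structure. We must also cover those $\ell\propnest W$ for which $\delta_{\ell^\orth}(x,y)$ is large. If $W=S$, then $\ell^\orth$ is maximal in $\frakK$ and so equals some $T_i$; it suffices to add all the $T_i^\orth$ to the list.

If $W\in\frakK$, then $\delta_{\ell^\orth}(x,P_W)$ or $\delta_{\ell^\orth}(y,P_W)$ is large. We claim that each option occurs for at most one $\ell\propnest W$, so that two more domains suffice. Indeed, distinct linear domains $\ell_1,\ell_2\propnest W$ are transverse, hence so are $\ell_1^\orth$ and $\ell_2^\orth$. Both of their product regions come close to $P_W$. So, if $\delta_{\ell_1^\orth}(x,P_W)$ and $\delta_{\ell_2^\orth}(x,P_W)$ were both large, consistency would fail.

\medskip
\textbf{Partial realisation.} It is enough to show that, for $V\orth V'$, the map $(p'_V,p'_{V'})$ is coarsely onto when restricted to the points near both $P_V$ and $P_{V'}$. If $V'=V^\orth$, either nothing was modified or this follows from Proposition~\ref{prop:newlines}.\ref{it:split}. Otherwise $V'\propnest V^\orth$, so $p_{V^\orth}$ is bounded on these points. If $V$ is linear, the same item shows that on these points $p'_V$ is coarsely the composition of $p_V$ with a uniform quasi-isometry. The same holds for $V'$, so we conclude by partial realisation for the reduced structure.
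\end{proof}

\section{Invariance under quasi-isometry}\label{sec:main}

We first recall why the obstruction is necessary. The argument is essentially that of \cite{PS}; see also \cite{AH}.

\begin{lemma}\label{lem:obstruction}
Let $A\cong\Z^n$ be a subgroup of a HHG of rank $\nu$, and let $\gamma$ commensurate $A$. For some $k\le\nu$, there is a $\Q$-linear injection $A\otimes\Q\to\R^k$ which intertwines the action of $\gamma$ with a signed permutation matrix.
\end{lemma}

\begin{proof}
For $a\ne1$ in $A$, let $\Bg(a)$ be the set of domains on which $\langle a\rangle$ has unbounded projection. It is non-empty, its elements are pairwise orthogonal, and a power of $a$ acts loxodromically on each of their coordinate spaces \cite[Section 6]{DHS}, \cite[Theorem 3.1]{DHSc}.

Let $U\in\Bg(a)$ and $V\in\Bg(b)$. Since $a$ permutes $\Bg(b)$, some power of $a$ fixes both $U$ and $V$ and is loxodromic on $\C U$. So $\rho^V_U$ cannot be defined, and by symmetry neither can $\rho^U_V$. Thus $U=V$ or $U\orth V$, and the union $\mathcal B$ of all the $\Bg(a)$ has at most $\nu$ elements.

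A finite index subgroup of $A$ fixes each $U\in\mathcal B$, together with the endpoints of a loxodromic element on $\C U$. The Busemann quasimorphisms give homomorphisms $\beta_U$ from this subgroup to $\R$, whose absolute values are the stable translation lengths. They are jointly injective, and $\gamma$ permutes them up to sign.
\end{proof}

\begin{thm}\label{thm:main}
Let $\Gamma$ be a finitely generated group quasi-isometric to a HHG $G$ of rank at most two. Then the three conditions of Theorem~\ref{intro:main} are equivalent. They always hold if $G$ has no isolated pairs.
\end{thm}

\begin{proof}
If $\Gamma$ is a HHG, then its rank is at most two by Theorem~\ref{thm:BHS}. A signed permutation matrix of size at most two has order dividing four, so Lemma~\ref{lem:obstruction} shows that (1) implies (2). Clearly (2) implies (3).

Now assume that (3) holds, or that there are no isolated pairs. If $\frakK=\emptyset$, then $\Gamma$ is hyperbolic. Otherwise Propositions~\ref{prop:newlines} and~\ref{prop:newHHS} give a HHS structure on $\Gamma$, and an action on $\frakT$ with finitely many orbits. It remains to make the coordinates equivariant, which we do by the usual conversion of a quasi-action into an action (compare \cite{Manning}).

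Fix a large $R$. Let $\mathcal E W$ be the graph with vertex set $\Gamma$, in which distinct $a$ and $b$ are adjacent if $\delta'_{\gamma W}(\gamma a,\gamma b)\le R$ for some $\gamma\in\Gamma$. By Proposition~\ref{prop:newlines}.\ref{it:inv}, adjacent vertices are at uniformly bounded $\delta'_W$-distance. Conversely, $p'_W$ is coarsely onto a geodesic space, so any $a$ and $b$ are joined by a path of length $\lesssim\delta'_W(a,b)$. Hence $p'_W$ is a uniform quasi-isometry $\mathcal EW\to\D'W$.

Take the identity map $\Gamma\to\mathcal EW$ as projection. As relative projection from $V$ take the set $\bigcup_{\gamma}\gamma^{-1}P_{\gamma V}$, which is Hausdorff-close to $P_V$. The axioms are unaffected by uniform quasi-isometries of the coordinate spaces, so this is again a HHS structure. Left multiplication by $\gamma$ is an isomorphism $\mathcal EW\to\mathcal E(\gamma W)$, and it commutes with all projections and relative projections. So $\Gamma$ is a HHG.
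\end{proof}

Corollary~\ref{intro:torsionfree} follows, since a finite order element which acts with order three has a power of order three.

\begin{cor}\label{cor:raag}
Let $G$ be a HHG of rank at most two, in which every $\Z^2$ subgroup contains a non-trivial element whose centraliser is not virtually abelian. Then every finitely generated group quasi-isometric to $G$ is a HHG. This applies to the groups in Corollary~\ref{intro:raag}.
\end{cor}

\begin{proof}
The stabiliser of an isolated pair $\{\ell,\ell^\orth\}$ is virtually $\Z^2$. If $a$ is one of its infinite order elements, then $\emptyset\ne\Bg(a)\subseteq\{\ell,\ell^\orth\}$, so the centraliser of $a$ stabilises the pair. Hence $G$ has no isolated pairs.

A right-angled Artin group on a triangle-free graph is a HHG of rank at most two \cite{HHSI}. By \cite{Servatius}, each of its $\Z^2$ subgroups is conjugate into the subgroup spanned by a maximal join. The latter is a product of two free groups, and the $\Z^2$ subgroup meets both factors non-trivially. If the graph is connected and has at least three vertices, then one of the factors is non-abelian.
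\end{proof}

\begin{rem}[Rank three]\label{rem:LM}
Leary and Minasyan construct an HNN extension of $\Z^2$ which acts geometrically on the product of the Euclidean plane and a regular tree, and whose stable letter commensurates $\Z^2$ by a rotation of infinite order \cite{LM}. This group is torsion-free and quasi-isometric to $\Z^2\times F_2$. By Lemma~\ref{lem:obstruction}, none of its finite index subgroups is a HHG.
\end{rem}

\section{Application to short HHG}\label{sec:short}

By \cite[Definition 3.9 and Theorem 3.10]{Man1}, a finitely generated group $\Gamma$ is a short HHG if it admits \emph{blowup materials}, that is, the following data.
\begin{enumerate}[label=(B\arabic*)]
\item\label{B1} A cocompact action on a graph $\overline X$ without triangles, squares, or isolated vertices.
\item\label{B2} An equivariant family of cyclic normal subgroups $Z_v\le\Stab(v)$, with hyperbolic quotients, such that $Z_v$ acts trivially on the link of $v$.
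\item\label{B3} For adjacent $v,w$, the group $\langle Z_v,Z_w\rangle$ has finite index in $\Stab(v)\cap\Stab(w)$, and $Z_w$ has quasiconvex image in $\Stab(v)/Z_v$.
\item\label{B4} $\Gamma$ is weakly hyperbolic relative to the vertex stabilisers.
\item\label{B5} If $Z_v$ is infinite, a homogeneous quasimorphism on a finite index normal subgroup of $\Stab(v)$ centralising $Z_v$, which is unbounded on $Z_v$ and vanishes on $Z_w$ for all neighbours $w$ (after intersecting with that subgroup).
\item\label{B6} For each orbit representative $v$, a coarsely Lipschitz coarse retraction $\Gamma\to\Stab(v)$ with the following properties, where vertices are identified with cosets of stabilisers. It sends the coset of each neighbour of $v$ near itself. It sends the coset of each vertex at distance at least two near some $gZ_w$, where $g\in\Stab(v)$ and $w$ belongs to a fixed set of orbit representatives for the neighbours of $v$.
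\end{enumerate}

\begin{thm}\label{thm:short}
Let $G$ be a HHG of rank at most two in which no two non-linear closed domains are orthogonal. If $\Gamma$ is quasi-isometric to $G$ and satisfies the conditions of Theorem~\ref{intro:main}, then $\Gamma$ is a short HHG. This applies to the groups $G$ in Theorem~\ref{intro:short}.
\end{thm}

\begin{proof}
If $W\in\frakK$ is non-linear, then $F_W$ contains a quasi-isometrically embedded trivalent tree, by Lemma~\ref{lem:regions}.\eqref{it:types}. So two orthogonal non-linear domains yield a quasi-isometrically embedded $F_2\times F_2$. A short HHG has rank at most two, and any two of its orthogonal unbounded domains include one of the bottom level quasilines \cite[Section 2]{Man1}. This proves the last assertion.

If $\frakK=\emptyset$, then $\Gamma$ is hyperbolic, and a free orbit of disjoint edges, with trivial $Z_v$, provides blowup materials. Otherwise consider the graph whose vertices are the linear domains, with edges given by orthogonality. For $v\in\frakK_0$, choose $Z_v$ equivariantly as in Lemma~\ref{lem:cyclic}. For an isolated pair, use the intersections of $A$ with the two rational axes from Case 2 of Proposition~\ref{prop:newlines}. To each vertex $v$ without neighbours, attach one leaf $w$ for each element of $\Stab(v)/Z_v$, so that $\Stab(w)=Z_v$, and set $Z_w=\{1\}$. Call the resulting graph $\overline X$. The conditions at the new leaves are immediate, using the retraction onto $Z_v$ given by $p'_v$, so we only check them at linear domains.

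\medskip
\textbf{\ref{B1}.} The action is cocompact by local finiteness of product regions, and there are no triangles by the bound on the rank. Suppose that distinct $v,v'$ have two common neighbours. Let $W$ be the largest unbounded domain orthogonal to both, given by Lemma~\ref{lem:perp}. Then $W$ is closed, and each of $W$ and $W^\orth$ contains two linear domains. So both are non-linear, against the assumption.

\medskip
\textbf{\ref{B2}--\ref{B4}.} Condition~\ref{B2} follows from Lemma~\ref{lem:cyclic}, and~\ref{B4} is the hyperbolicity of $\D S$. If $v,w\in\frakK_0$ are adjacent, then neighbourhoods of $P_v$ and $P_w$ intersect coarsely in $F_v\times F_w$. The group $\langle Z_v,Z_w\rangle$ acts coboundedly on this flat. Since cyclic subgroups of hyperbolic groups are quasiconvex, \ref{B3} follows. For isolated pairs, \ref{B2} and~\ref{B3} hold by construction.

\medskip
\textbf{\ref{B5}.} For an isolated pair, use the coordinates on $A$. For an orbit representative $v\in\frakK_0$, the map $p'_v$ is a quasimorphism on the centraliser of $Z_v$ in $\Stab(v)$, by Lemma~\ref{lem:NR}, and it is unbounded on $Z_v$. A neighbour $w$ satisfies $w\propnest v^\orth$, so $w$-slices have bounded $\Delta_v$-diameter. Hence $p'_v$ is bounded on $Z_w$, and we take its homogenisation.

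\medskip
\textbf{\ref{B6}.} We use the gate $\gate_v$. The requirement for neighbours is~\eqref{eq:gate}. The coset of a vertex at distance at least two lies near $P_u$, for some linear $u\trans v$. The set $\gate_v(P_u)$ has uniformly bounded projection to all domains, except those nested in both $v^\orth$ and $u^\orth$. Such a domain has a non-linear complement, so it is linear, and is a common neighbour $w$ of $u$ and $v$. There is at most one of these. Hence $\gate_v(P_u)$ is either uniformly bounded, or lies near a $w$-slice in $P_v$. In the second case it lies near $Z_wa=aZ_{a^{-1}w}$, for some $a\in\Stab(v)$ near $P_w$. There are finitely many possibilities for $a^{-1}w$, so~\ref{B6} holds.
\end{proof}

\begin{thebibliography}{DDLS24}

\bibitem[ABD21]{ABD} C. Abbott, J. Behrstock, and M. G. Durham. Largest acylindrical actions and stability in hierarchically hyperbolic groups. \emph{Trans. Amer. Math. Soc. Ser. B}, 8, 2021.

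\bibitem[AM24]{AM} D. Ascari and F. Milizia. Weakly bounded cohomology classes and a counterexample to a conjecture of Gromov. \emph{Geom. Funct. Anal.}, 34, 2024.

\bibitem[AH26]{AH} P. Azuelos and M. Hagen. Periodic quasiflats in hierarchically hyperbolic spaces. arXiv:2608.01513.

\bibitem[BHS17a]{HHSI} J. Behrstock, M. F. Hagen, and A. Sisto. Hierarchically hyperbolic spaces I: Curve complexes for cubical groups. \emph{Geom. Topol.}, 21, 2017.

\bibitem[BHS17b]{asdim} J. Behrstock, M. F. Hagen, and A. Sisto. Asymptotic dimension and small-cancellation for hierarchically hyperbolic spaces and groups. \emph{Proc. Lond. Math. Soc.}, 114, 2017.

\bibitem[BHS19]{HHSII} J. Behrstock, M. F. Hagen, and A. Sisto. Hierarchically hyperbolic spaces II: Combination theorems and the distance formula. \emph{Pacific J. Math.}, 299, 2019.

\bibitem[BHS21]{quasiflats} J. Behrstock, M. F. Hagen, and A. Sisto. Quasiflats in hierarchically hyperbolic spaces. \emph{Duke Math. J.}, 170, 2021.

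\bibitem[Bow13]{Bow13} B. H. Bowditch. Coarse median spaces and groups. \emph{Pacific J. Math.}, 261, 2013.

\bibitem[Bow16]{Bow16} B. H. Bowditch. Some properties of median metric spaces. \emph{Groups Geom. Dyn.}, 10, 2016.

\bibitem[Bow18]{Bow18} B. H. Bowditch. Large-scale rigidity properties of the mapping class groups. \emph{Pacific J. Math.}, 293, 2018.

\bibitem[But22]{Button} J. O. Button. Generalised Baumslag--Solitar groups and hierarchically hyperbolic groups. Preprint, 2022.

\bibitem[CCT26]{CCT} C. H. Cashen, M. Chu, and J. Tao. Hierarchical hyperbolicity of Coxeter groups. arXiv:2611.17426.

\bibitem[DDLS21]{DDLS} S. Dowdall, M. G. Durham, C. J. Leininger, and A. Sisto. Extensions of Veech groups II: Hierarchical hyperbolicity and quasi-isometric rigidity. arXiv:2111.00685.

\bibitem[DHS17]{DHS} M. G. Durham, M. F. Hagen, and A. Sisto. Boundaries and automorphisms of hierarchically hyperbolic spaces. \emph{Geom. Topol.}, 21, 2017.

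\bibitem[DHS20]{DHSc} M. G. Durham, M. F. Hagen, and A. Sisto. Correction to the article Boundaries and automorphisms of hierarchically hyperbolic spaces. \emph{Geom. Topol.}, 24, 2020.

\bibitem[FS23]{FS} R. Frigerio and A. Sisto. Central extensions and bounded cohomology. \emph{Ann. H. Lebesgue}, 6, 2023.

\bibitem[HHP23]{HHP} T. Haettel, N. Hoda, and H. Petyt. Coarse injectivity, hierarchical hyperbolicity and semihyperbolicity. \emph{Geom. Topol.}, 27, 2023.

\bibitem[HMS24]{HMS} M. Hagen, A. Martin, and A. Sisto. Extra-large type Artin groups are hierarchically hyperbolic. \emph{Math. Ann.}, 388, 2024.

\bibitem[HRSS25]{HRSS} M. Hagen, J. Russell, A. Sisto, and D. Spriano. Equivariant hierarchically hyperbolic structures for 3-manifold groups via quasimorphisms. \emph{Ann. Inst. Fourier}, 75, 2025.

\bibitem[HK18]{HK} J. Huang and B. Kleiner. Groups quasi-isometric to right-angled Artin groups. \emph{Duke Math. J.}, 167, 2018.

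\bibitem[KL97]{KL} M. Kapovich and B. Leeb. Quasi-isometries preserve the geometric decomposition of Haken manifolds. \emph{Invent. Math.}, 128, 1997.

\bibitem[LM21]{LM} I. J. Leary and A. Minasyan. Commensurating HNN extensions: nonpositive curvature and biautomaticity. \emph{Geom. Topol.}, 25, 2021.

\bibitem[Man24]{Man1} G. Mangioni. Short hierarchically hyperbolic groups I: uncountably many coarse median structures. arXiv:2410.09232.

\bibitem[Man26]{Man2} G. Mangioni. A continuum of coarse medians for all mapping class groups and right-angled groups. arXiv:2610.09162.

\bibitem[Mann05]{Manning} J. F. Manning. Geometry of pseudocharacters. \emph{Geom. Topol.}, 9, 2005.

\bibitem[Mar22]{Margolis} A. Margolis. Discretisable quasi-actions I: Topological completions and hyperbolicity. Preprint, 2022.

\bibitem[MN24]{MN} A. Margolis and H. T. Nguyen. Quasi-isometric rigidity of extended admissible groups. arXiv:2401.03635.

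\bibitem[NR97]{NR} W. D. Neumann and L. Reeves. Central extensions of word hyperbolic groups. \emph{Ann. of Math.}, 145, 1997.

\bibitem[NWZ19]{NWZ} G. A. Niblo, N. Wright, and J. Zhang. A four point characterisation for coarse median spaces. \emph{Groups Geom. Dyn.}, 13, 2019.

\bibitem[PS23]{PS} H. Petyt and D. Spriano. Unbounded domains in hierarchically hyperbolic groups. \emph{Groups Geom. Dyn.}, 17, 2023.

\bibitem[Ser89]{Servatius} H. Servatius. Automorphisms of graph groups. \emph{J. Algebra}, 126, 1989.

\end{thebibliography}

\end{document}
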